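\documentclass[10pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{corollary}{Corollary}[section]

\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\A{\mathcal{A}}
\def\C{\mathcal{C}}
\def\Rad{\mathcal{R}}
\def\mes{\mathcal{P}}
\def\dd{\,\mathrm{d}}
\def\gap{\mathrm{Gap}}
\def\one{\mathbf{1}}
\def\la{\langle}
\def\ra{\rangle}

\title{Infinite zero-sum games: fictitious play, online learnability and superreflexivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study fictitious play in bounded zero-sum games with arbitrary action sets, without compactness or continuity, and we answer two questions. The first asks on which families of games the procedure converges uniformly. We show that the worst duality gap over all subgames tends to a combinatorial constant of the family: the supremum of the margins with which it contains arbitrarily large ``larger number'' games. In particular, the convergence is uniform over the subgames of a game if and only if this game is online learnable. We also find the optimal rate in terms of the sequential Rademacher complexity. The second question concerns bilinear games and monotone variational inequalities on bounded subsets of $E^*\times E$, where $E$ is a Banach space. We prove that fictitious play solves all of them if and only if $E$ is superreflexive.
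\end{abstract}

\section{Introduction}

Fictitious play was proposed by Brown in \cite{Brown} as a method for solving two-player zero-sum games. At every round, each player chooses a best response to the empirical distribution of the past actions of the opponent. Robinson proved in \cite{Robinson} that, in a finite game, the duality gap of these distributions tends to zero. Her proof is an induction on the number of actions, and the resulting rate deteriorates as this number grows (see \cite{Shapiro}, and \cite{DP,Wang,ALW} for lower bounds). Danskin extended the theorem in \cite{Danskin54,Danskin81} to continuous payoffs on compact action sets. The proofs through the continuous time best response dynamics in \cite{Harris,HofSor} also rest on compactness.

Many infinite games have no such structure. Examples are win-lose games on infinite sets, Bayesian games with general information, and bilinear games on bounded subsets of a Banach space. Some of them are known to be solvable by other methods. If the payoff functions form an online learnable class, then approximate equilibria can be obtained from no-regret algorithms (see \cite{HLM,DG}). Assos, Attias, Dagan, Daskalakis and Fishelson showed in \cite{AADDF} that a variant of the double oracle algorithm, which solves an auxiliary game at each iteration, also succeeds in this case. These results leave open whether fictitious play solves such games and, more generally, which property of the payoff makes it converge. Regret bounds do not settle the matter, since a player following fictitious play can have linear regret even with two actions.

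Our first contribution answers this question. A {\it ladder} is a sequence of action pairs in which every pair beats all the earlier ones by a fixed margin, as in the game where the larger number wins. The main result of the article, Theorem \ref{main}, concerns an arbitrary family of games and best responses with vanishing positive errors. It states that the worst gap at round $n$, over all subgames, converges to the supremum of the margins of arbitrarily high ladders. Hence uniform convergence is equivalent to online learnability (Corollary \ref{learnable}). Theorem \ref{rate} is a quantitative form of this fact: up to a constant factor, the gap after $2^{m+1}$ rounds is at most the normalized sequential Rademacher complexity at horizon $m$, plus $1/m$. This is optimal for every regular growth of the complexity (Proposition \ref{sharp}). In a win-lose game of Littlestone dimension $d$, accuracy $\eta$ is thus reached in $\exp(O(d/\eta^2))$ rounds, a bound of the same form as the one in \cite{AADDF}. We also show that Danskin's theorem is false for separately continuous payoffs (Proposition \ref{separately}).

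Our second contribution deals with the extension of fictitious play to monotone variational inequalities, due to Hammond \cite{Hammond}. Her conjecture on its convergence was recently proved, in finite dimension, by Hough \cite{Hough}, and Harks \cite{Harks} obtained the bound $O((\log\log n/\log n)^{1/3})$ for Lipschitz operators in the Euclidean setting. In Theorems \ref{vi} and \ref{banach} we prove convergence, with a rate, on every bounded convex subset of a superreflexive space. For every other Banach space we construct a bilinear game in which all best responses along the play are unique and the gap remains constant. We are not aware of an earlier characterization of the games, or of the spaces, in which fictitious play converges.

The plan is the following. Section \ref{prelim} contains the definitions, the facts from learning theory that we use, and a basic example. In Section \ref{zerosum} we compute the limit of the worst gap and then the rate of convergence. Section \ref{monotone} is devoted to variational inequalities and to the characterization of superreflexivity.

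\section{The game and the fictitious play procedure}\label{prelim}

By a {\it game} we mean a function $A:X\times Y\to[-1,1]$, where $X$ and $Y$ are nonempty sets. The first player maximizes $A$ and the second one minimizes it. A {\it subgame} is the restriction of $A$ to a nonempty set $X'\times Y'$. We write $\mes(X)$ for the set of finitely supported probability measures on $X$, and we extend $A$ bilinearly to $\mes(X)\times\mes(Y)$. The duality gap of $(p,q)\in\mes(X)\times\mes(Y)$ is
$$
\gap(p,q):=\sup_{x\in X}A(x,q)-\inf_{y\in Y}A(p,y)\geq 0 .
$$
Best responses may not exist, so we allow errors, as in \cite{LC}. Let $\N=\{1,2,\dots\}$. In the whole article we suppose that \medskip\\
{\bf(H1)} $(\epsilon_n)_{n\in\N}$ is a given sequence of nonnegative numbers which tends to $0$.

\begin{definition}\label{def_fp}
Let $(x_n,y_n)$ be a finite or infinite sequence in $X\times Y$, and let $p_n$ and $q_n$ be the empirical distributions of $(x_1,\dots,x_n)$ and $(y_1,\dots,y_n)$. The sequence is a fictitious play if, for all $n$,
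\begin{equation}\label{fp}
A(x_{n+1},q_n)\geq\sup_{x\in X}A(x,q_n)-\epsilon_n,\qquad A(p_n,y_{n+1})\leq\inf_{y\in Y}A(p_n,y)+\epsilon_n .
\end{equation}
It is called exact if $\epsilon_n=0$ for all $n$.
\end{definition}

No tie-breaking rule is imposed. The version with alternating moves satisfies \eqref{fp} with $\epsilon_n=4/(n+1)$. Given a nonempty family $\A$ of games, we set
$$
\Gamma_n(\A):=\sup\gap(p_n,q_n),
$$
where the supremum is over all subgames of members of $\A$ and all fictitious plays of length $n$ in them. Best responses and gaps are computed in the subgame. Thus $\Gamma_n(\A)\to0$ means that fictitious play converges at a rate which does not depend on the available actions. When $\A=\{A\}$ we write $A$ in place of $\A$.

\begin{definition}\label{def_ladder}
A ladder of height $N$ and margin $\mu\geq0$ in a game $A$ is a sequence $(x_i,y_i)_{i=1}^N$ such that
$$
A(x_j,y_i)-A(x_i,y_j)\geq\mu\qquad\forall\;1\leq i<j\leq N .
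$$
We denote by $\lambda(\A)$ the supremum of the numbers $\mu$ such that, for every $N$, some member of $\A$ contains a ladder of height $N$ and margin $\mu$.
\end{definition}

The condition $\lambda(A)=0$ is a finitary form of Grothendieck's double limit condition. It is called stability in model theory, and finiteness of the threshold dimensions in learning theory. To measure rates we use the {\it sequential Rademacher complexity} of \cite{RST},
\begin{equation}\label{def_rad}
\Rad_m(A):=\sup_{\xi_1,\dots,\xi_m}\E\,\sup_{y\in Y}\sum_{k=1}^m\sigma_k\,A\big(\xi_k(\sigma_1,\dots,\sigma_{k-1}),y\big),
\end{equation}
where the $\sigma_k$ are independent uniform signs and $\xi_k$ ranges over the maps from $\{-1,1\}^{k-1}$ to $X$. This quantity does not increase when we pass to a subgame.

\begin{remark}\label{known}
We will use the following known facts about the class $\mathcal F:=\{A(\cdot,y)\;|\;y\in Y\}$.\smallskip\\
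{\rm(i)} We have $\Rad_m(A)\leq m$, and $\Rad_m(A)\leq\sqrt{2m\log|Y|}$ if $Y$ is finite {\rm(}see {\rm\cite{RST})}.\smallskip\\
{\rm(ii)} If $A$ takes values in $\{0,1\}$ and $\mathcal F$ has Littlestone dimension $d$, then $\Rad_m(A)\leq C\sqrt{dm}$ for a universal constant $C$ {\rm(}see {\rm\cite{Alon})}.\smallskip\\
{\rm(iii)} The class $\mathcal F$ is online learnable, i.e.\ it admits a predictor with sublinear regret for the absolute loss, if and only if $\Rad_m(A)=o(m)$, and if and only if its sequential fat-shattering dimension is finite at every scale {\rm(}see {\rm\cite{RST})}. The last property is equivalent to $\lambda(A)=0$ {\rm(}see {\rm\cite{AB})}. For values in $\{0,1\}$ it says that the Littlestone dimension is finite, and the equivalence goes back to Shelah and Hodges {\rm(}see {\rm\cite{Hodges})}.\smallskip\\
Facts {\rm(ii)} and {\rm(iii)} are needed only in Corollary \ref{learnable}.
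\end{remark}

The following skew-symmetric game on $\N\times\N$ will be used several times:
\begin{equation}\label{def_B}
B(i,j):=\frac ji\,\one_{\{j<i\}}-\frac ij\,\one_{\{i<j\}} .
\end{equation}
As in the non zero-sum example of \cite{Conitzer}, the players choose a new action at every round.

\begin{lemma}\label{example}
Let $S_n(i):=\sum_{j=1}^nB(i,j)$. Then $S_n(n+1)=n/2$, and $S_n(i)\leq n/2-1/6$ for $i\neq n+1$. Consequently, the only exact fictitious play in $B$ which starts at $(1,1)$ is $x_n=y_n=n$, and $\gap(p_n,q_n)=1$ for all $n$.
\end{lemma}
\begin{proof}
For $i\leq n$ we have $S_n(i)\leq\sum_{j<i}j/i\leq(n-1)/2$. For $i>n$ we have $S_n(i)=n(n+1)/(2i)$. This equals $n/2$ if $i=n+1$, and it is at most $n/2-n/(2n+4)\leq n/2-1/6$ otherwise. Since $\sum_{i\leq n}B(i,j)=-S_n(j)$, the last assertion follows by induction.
\end{proof}

\begin{proposition}\label{separately}
There exists a separately continuous game on compact metric spaces with the following properties. Each player has a unique optimal strategy, which is pure. There is an exact fictitious play, with unique best responses, which never uses this strategy and satisfies $\gap(p_n,q_n)=1$ for all $n$.
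\end{proposition}
\begin{proof}
Add an isolated point $*$ to the one-point compactification $\N\cup\{\infty\}$. Extend $B$ to a skew-symmetric function by $B(\infty,j):=0$ and $B(*,j):=1/4$ for $j\in\N\cup\{\infty\}$. It is separately continuous because $B(i,j)\to0$ as $i\to\infty$, for every $j\in\N$. The value is $0$, and $*$ beats every other action, so it is the only optimal strategy. The total payoffs of $\infty$ and $*$ against $1,\dots,n$ are $0$ and $n/4$. Both are less than $n/2$, and hence the play in Lemma \ref{example} is unchanged.
\end{proof}

\section{Convergence of fictitious play in zero-sum games}\label{zerosum}

In continuous time, the unnormalized gap is constant along fictitious play (see \cite{Harris,HofSor}). In discrete time it may increase whenever a best response changes. We will not estimate these increments one by one. Instead, we compare the play with its averages over windows of many different lengths.

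\subsection{Approximate plays}

Given step functions $x:[0,1]\to X$ and $y:[0,1]\to Y$, set
$$
K(t,r):=A(x(t),y(r))-A(x(r),y(t)),\qquad G(t):=\sup_{(x',y')\in X\times Y}\int_0^t\big[A(x',y(r))-A(x(r),y')\big]\dd r .
$$
Then $|K|\leq2$, $G(0)=0$ and $G$ is $2$-Lipschitz. We call $(x,y)$ a {\it $\delta$-play} if
\begin{equation}\label{basic}
G(t)-G(s)\leq\int_s^tK(t,r)\dd r+\delta\qquad\forall\;0\leq s\leq t\leq1 .
\end{equation}
With $\epsilon_0:=0$, define
$$
\delta_n:=\frac2n\Big(1+\max_{0\leq k<n}k\epsilon_k\Big).
$$
By {\bf(H1)} we have $\delta_n\to0$. In the exact case $\delta_n=2/n$.

\begin{lemma}\label{interpolation}
Every fictitious play of length $n$ yields a $\delta_n$-play with $G(1)=\gap(p_n,q_n)$.
\end{lemma}
\begin{proof}
Put $(x(t),y(t)):=(x_{k+1},y_{k+1})$ for $t\in(k/n,(k+1)/n]$, and $(x(0),y(0)):=(x_1,y_1)$. For $t$ in this interval, \eqref{fp} gives
$$
G(t)\leq G(k/n)+\frac2n\leq\int_0^{k/n}K(t,r)\dd r+\frac{2k\epsilon_k+2}{n}\leq\int_0^tK(t,r)\dd r+\delta_n,
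$$
since $K(t,r)=0$ for $r\in(k/n,t]$. The choice $(x',y')=(x(t),y(t))$ gives $G(s)\geq\int_0^sK(t,r)\dd r$. Subtracting, we obtain \eqref{basic}.
\end{proof}

\subsection{The limit of the worst gap}

\begin{theorem}\label{main}
Assume {\bf(H1)} and let $\A$ be a nonempty family of games. Then the following assertions hold.\smallskip\\
{\rm(i)} $\limsup_{n\to\infty}\Gamma_n(\A)\leq\lambda(\A)$.\smallskip\\
{\rm(ii)} Suppose that $\epsilon_n>0$ for all $n\in\N$, or that the members of $\A$ take their values in a common finite set. Then $\Gamma_n(\A)\geq\lambda(\A)$ for all $n$, and therefore
$$
\lim_{n\to\infty}\Gamma_n(\A)=\lambda(\A).
$$
\end{theorem}

The proof requires two consequences of Ramsey's theorem. The first one is standard.

\begin{lemma}\label{homogeneous}
Let $0<2\eta<\mu<\lambda(\A)$. There exist $\alpha<\beta$, with $\beta-\alpha\geq\mu-2\eta$, such that for every $N$ some $A\in\A$ contains a sequence $(x_i,y_i)_{i=1}^N$ with
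\begin{equation}\label{levels}
A(x_i,y_j)\in[\beta,\beta+\eta]\quad\mbox{if } j<i,\qquad A(x_i,y_j)\in[\alpha-\eta,\alpha]\quad\mbox{if } j\geq i .
\end{equation}
\end{lemma}
\begin{proof}
In a ladder of margin $\mu$, give the pair $i<j$ the color $\big(\eta\lceil A(x_i,y_j)/\eta\rceil,\,\eta\lfloor A(x_j,y_i)/\eta\rfloor\big)$. The set of colors is finite and depends only on $\eta$. By Ramsey's theorem, some color $(\alpha,\beta)$ has arbitrarily large monochromatic sets, and then $\beta-\alpha\geq\mu-2\eta$. Relabel such a set as $1,\dots,2N$ and keep the pairs $(x_{2i-1},y_{2i})$.
\end{proof}

The second one says that mixing does not increase the margin. It is a finitary analogue of the quantitative Krein theorem in \cite{CMR}. Bounds of this type, with a constant factor lost in the margin, appear in \cite{AADDF}, where ladders of mixed strategies are used to analyze the double oracle algorithm. Here we need to avoid any loss.

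\begin{lemma}\label{purification}
Let $\overline\A$ be the family of the extensions to $\mes(X)\times\mes(Y)$ of the members of $\A$. Then $\lambda(\overline\A)=\lambda(\A)$.
\end{lemma}
\begin{proof}
The games $A$ and $(y,x)\mapsto-A(x,y)$ have the same ladders, and the two players can be allowed to mix one after the other. It therefore suffices to prove $\lambda(\A')\leq\lambda(\A)$, where $\A'$ consists of the extensions to $\mes(X)\times Y$.

Let $0<6\eta<\mu<\lambda(\A')$, so that $\eta<1$. Fix $N\in\N$ and set $\ell:=\lceil3N/\eta\rceil$. Lemma \ref{homogeneous} provides, for $M$ as large as we wish, a game $A\in\A$ and a sequence $(\pi_i,y_i)_{i=1}^M$ in $\mes(X)\times Y$ satisfying \eqref{levels}. Consider the pairs $(a,b)$ of elements of $\eta\mathbb Z\cap[-3,3]$ with $b-a\geq\mu-6\eta$. We say that a set $S\subseteq\{1,\dots,M\}$ with $2N$ elements has {\it type} $(a,b)$ if there exists $x\in X$ such that $A(x,y_j)\geq b$ for the $N$ smallest $j\in S$, and $A(x,y_j)\leq a$ for the $N$ largest.

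We claim that every set $T$ of $2\ell+1$ indices contains a subset which has a type. Let $i$ be the median of $T$, and let $T_-$ and $T_+$ be the sets of elements of $T$ below and above $i$. By \eqref{levels}, some $x$ in the support of $\pi_i$ satisfies $b_0-a_0\geq\mu-2\eta$, where
$$
b_0:=\frac1\ell\sum_{j\in T_-}A(x,y_j),\qquad a_0:=\frac1\ell\sum_{j\in T_+}A(x,y_j).
$$
Let $\phi$ be the proportion of indices $j\in T_-$ with $A(x,y_j)\geq b_0-\eta$. Then $b_0\leq\phi+(1-\phi)(b_0-\eta)$, which gives $\phi\geq\eta/3$. So there are at least $N$ such indices. In the same way, $A(x,y_j)\leq a_0+\eta$ for at least $N$ indices $j\in T_+$. The claim follows by rounding $b_0-\eta$ down, and $a_0+\eta$ up, to multiples of $\eta$.

Now color each set of $2N$ indices with one of its types, or with an extra color if it has none. If $M$ is large, Ramsey's theorem gives a set $T=\{j_1<\dots<j_{2\ell+1}\}$ all of whose subsets with $2N$ elements have the same color. By the claim, this color is a type $(a,b)$. For $i=1,\dots,N$, let $x_i'\in X$ be an action associated with the subset $\{j_i,\dots,j_{i+2N-1}\}$, and set $y_i':=y_{j_{N+i}}$. Then $A(x_i',y_k')\geq b$ if $k<i$, and $A(x_i',y_k')\leq a$ if $k\geq i$. Thus $(x_i',y_i')_{i=1}^N$ is a ladder in $A$ of margin $\mu-6\eta$. Since $N$, $\eta$ and $\mu$ are arbitrary, the lemma is proved.
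\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\rm(i)} Let $0<\mu<\mu'<\limsup_n\Gamma_n(\A)$, $\eta\in(0,\mu/5)$ and $N\in\N$. Define
$$
s_0:=\frac{\mu'-\mu}{2},\qquad h_i:=s_0\eta^i\quad(i=1,\dots,N),\qquad\delta:=\eta h_N .
$$
By Lemma \ref{interpolation}, some subgame of a member $A$ of $\A$ has a $\delta$-play with $G(1)\geq\mu'$. Let $s$ maximize $t\mapsto G(t)-\mu t$ on $[0,1]$. Then $2s\geq G(s)-\mu s\geq\mu'-\mu$, so that $s\geq s_0$, and
$$
G(s)-G(s-h_i)\geq\mu h_i\qquad\forall\;i=1,\dots,N .
$$
Let $i<j$ and $t\in[s-h_j,s]$. We apply \eqref{basic} between $s-h_i$ and $t$. Since $G$ is $2$-Lipschitz and $|K|\leq2$, we get
$$
\mu h_i\leq G(t)-G(s-h_i)+2h_j\leq\int_{s-h_i}^{s}K(t,r)\dd r+\delta+4h_j\leq\int_{s-h_i}^{s}K(t,r)\dd r+5\eta h_i .
$$
Denote by $\pi_i$ and $\chi_i$ the laws of $x(r)$ and $y(r)$ when $r$ is uniform on $[s-h_i,s]$. Dividing by $h_i$ and averaging over $t\in[s-h_j,s]$ yields
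$$
A(\pi_j,\chi_i)-A(\pi_i,\chi_j)\geq\mu-5\eta .
$$
As $N$ is arbitrary, $\lambda(\overline\A)\geq\mu-5\eta$. Assertion (i) now follows from Lemma \ref{purification}.

{\rm(ii)} Fix $n$ and let $0<2\eta<\mu<\lambda(\A)$. In the first case we take $\eta\leq\min_{1\leq k\leq n}\epsilon_k$. In the second one we take $\eta$ smaller than the distance between any two distinct payoffs. Consider the subgame formed by the actions in \eqref{levels}, with $N=n+1$. All its payoffs lie in $[\alpha-\eta,\beta+\eta]$. If $(x_k,y_k)$ is played at round $k$, then
$$
A(x_{k+1},q_k)\geq\beta,\qquad A(p_k,y_{k+1})\leq\alpha\qquad\forall\;k\leq n .
$$
So these actions are best responses up to $\eta$. In the second case they are exact best responses, because each interval in \eqref{levels} contains only one payoff. In both cases we have a fictitious play, and $\gap(p_n,q_n)\geq\beta-\alpha\geq\mu-2\eta$. We conclude by letting $\eta\to0$ and $\mu\to\lambda(\A)$.
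\end{proof}

\begin{remark}
{\rm(i)} The lower bound is not an effect of ties. Replace the payoffs in \eqref{levels} by $\beta$ and $\alpha$, respectively, and add $\eta B(i,j)$. This changes the subgame by at most $2\eta$. By Lemma \ref{example}, the same sequence is then an exact fictitious play with unique best responses, and its gap is at least $\beta-\alpha$.\smallskip\\
{\rm(ii)} Some assumption is needed in Theorem \ref{main}{\rm(ii)}. The game $A(x,y)=(\mathrm{sign}(x-y)+x-y)/2$ on $[0,1]^2$ has $\lambda(A)\geq1$. However, in every subgame an exact best response is the largest available action, so that $\Gamma_n(A)\leq2/n$ in the exact case.\smallskip\\
{\rm(iii)} The subgames cannot be left out either, since any game can be made trivial by adding a dominant action for each player. Convergence without uniformity is characterized, for bilinear games, in Theorem \ref{banach}.
\end{remark}

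\subsection{Rate of convergence}

To obtain a rate we build the maps $\xi_k$ in \eqref{def_rad} from the play itself, by means of a randomly shifted dyadic grid, a device familiar from harmonic analysis. The next lemma will also serve in Section \ref{monotone}.

\begin{lemma}\label{tree}
Let $x:\R\to X$ and $y:\R\to Y$ be $1$-periodic, and suppose that $\kappa(t,r):=A(x(t),y(r))$ is Borel measurable. For $h>0$ set
\begin{equation}\label{omega}
\omega(h):=\frac1h\int_0^1\int_0^h\big[\kappa(t,t-u)-\kappa(t,t+u)\big]\dd u\dd t .
\end{equation}
Then $\sum_{k=1}^m\omega(v2^{-k})\leq2\Rad_m(A)$ for all $v>0$ and $m\in\N$.
\end{lemma}
\begin{proof}
Let $\theta$ be uniform on $[0,1]$ and independent of the signs $(\sigma_k)_{k\in\N}$. With $h_k:=v2^{-k}$, define
$$
s_k:=\theta-\frac12\sum_{j<k}\sigma_jh_j,\qquad\zeta:=\theta-\frac12\sum_{j\geq1}\sigma_jh_j .
$$
The variable $s_k$ is uniform modulo $1$ and independent of $\sigma_k$. Moreover, $\frac12\sum_{j>k}\sigma_jh_j$ is uniform on $[-h_k/2,h_k/2]$. Hence $\zeta=s_k-\sigma_ku_k$, where $u_k$ is uniform on $[0,h_k]$ and independent of $(s_k,\sigma_k)$. It follows that $\E[\sigma_k\kappa(s_k,\zeta)]=\omega(h_k)/2$, and so
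$$
\frac12\sum_{k=1}^m\omega(h_k)=\E\sum_{k=1}^m\sigma_kA(x(s_k),y(\zeta)).
$$
For fixed $\theta$, the action $x(s_k)$ is a function of $\sigma_1,\dots,\sigma_{k-1}$. Thus the conditional expectation of the last sum, given $\theta$, is at most $\Rad_m(A)$.
\end{proof}

\begin{theorem}\label{rate}
Let $A$ be a game and let $m,n\in\N$ satisfy $2^m\delta_n\leq1$. Then every fictitious play satisfies
$$
\gap(p_n,q_n)\leq\frac{2\Rad_m(A)+4}{m}.
$$
In the exact case, for $n\geq4$, one can take $m=\lfloor\log_2n\rfloor-1$.
\end{theorem}
\begin{proof}
Consider the $\delta_n$-play of Lemma \ref{interpolation}, and extend it from $(0,1]$ to $\R$ with period $1$. Let $h\in(0,1]$. We take $s=\max\{t-h,0\}$ in \eqref{basic} and integrate over $t\in[0,1]$. The left hand side gives $\int_{1-h}^1G\geq hG(1)-h^2$. On the right hand side, replacing the lower limit $s$ by $t-h$ adds a triangle of area $h^2/2$ to the domain, and so it changes the integral by at most $h^2$. By periodicity,
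$$
\int_0^1\int_0^hK(t,t-u)\dd u\dd t=h\,\omega(h).
$$
Therefore $G(1)\leq\omega(h)+2h+\delta_n/h$. Adding these inequalities for $h=2^{-1},\dots,2^{-m}$ and using Lemma \ref{tree}, we find $mG(1)\leq2\Rad_m(A)+2+2^{m+1}\delta_n$.
\end{proof}

By symmetry, the same bound holds with the complexity of the class $\{A(x,\cdot)\;|\;x\in X\}$. We now show that the bound is optimal up to a universal factor.

\begin{proposition}\label{sharp}
Let $\rho:\N\to(0,\infty)$ be such that $\rho(1)=1$, $\rho(k)/\sqrt k$ is nondecreasing and $\rho(k)/k$ is nonincreasing. Let $\A_\rho$ be the family of finite games with $\Rad_k(A)\leq\rho(k)$ for all $k$. Then, in the exact case,
$$
\frac{\rho(m)}{3m}\leq\Gamma_n(\A_\rho)\leq\frac{6\rho(m)}{m}\qquad\mbox{for } n\geq4\mbox{ and } m=\lfloor\log_2n\rfloor-1 .
$$
The lower bound holds for a play with unique best responses.
\end{proposition}
\begin{proof}
The upper bound follows from Theorem \ref{rate}, since $\rho\geq1$. Set $\ell:=5m$ and $c:=\rho(\ell)/\ell\leq1$, and let $A$ be the restriction of $cB$ to $\{1,\dots,n+1\}^2$. Since $n+1\leq2^{m+2}$, we have $2\log(n+1)\leq\ell$. By Remark \ref{known}(i) and the monotonicity assumptions,
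$$
\Rad_k(A)\leq ck\leq\rho(k)\quad\mbox{if } k\leq\ell,\qquad\Rad_k(A)\leq c\sqrt{k\ell}\leq\rho(k)\quad\mbox{if } k\geq\ell .
$$
Thus $A\in\A_\rho$. By Lemma \ref{example}, the gap at round $n$ equals $c\geq\rho(m)/(\sqrt5\,m)$.
\end{proof}

\begin{corollary}\label{learnable}
Let $A$ be a game and $\mathcal F=\{A(\cdot,y)\;|\;y\in Y\}$.\smallskip\\
{\rm(i)} If $\epsilon_n>0$ for all $n\in\N$, then $\Gamma_n(A)\to0$ if and only if $\mathcal F$ is online learnable.\smallskip\\
{\rm(ii)} Suppose that $A$ takes values in $\{0,1\}$, let $d\geq1$ be the Littlestone dimension of $\mathcal F$, and consider exact plays. If $d=\infty$, then $\Gamma_n(A)=1$ for all $n$. Otherwise, $\Gamma_n(A)\leq C\sqrt{d/\log n}$ for $n\geq4$, with a universal constant $C$.
\end{corollary}
\begin{proof}
Assertion (i) follows from Theorem \ref{main} and Remark \ref{known}(iii). In (ii), the gap is at most $1$ and $\lambda(A)\in\{0,1\}$, so the case $d=\infty$ follows in the same way. For finite $d$ we combine Theorem \ref{rate} with Remark \ref{known}(ii).
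\end{proof}

\begin{remark}
{\rm(i)} The functions $A(x_i,\cdot)$ in \eqref{levels} are at mutual uniform distance at least $\beta-\alpha$. Hence $\lambda(A)=0$ if $A$ is continuous on a product of compact spaces, and Theorem \ref{main} contains the theorems of Robinson and Danskin.\smallskip\\
{\rm(ii)} Consider a Bayesian game on a probability space $\Omega$, with measurable payoff $u:\Omega\times I\times J\to[-1,1]$ and $J$ finite. The strategies are the maps $x:\Omega\to I$ and $y:\Omega\to J$ which are measurable for two arbitrary sub-$\sigma$-fields. The expected payoff is the scalar product, in $L^2(\Omega;\R^J)$, of $(u(\cdot,x(\cdot),j))_j$ and $(\one_{\{y=j\}})_j$. By orthogonality of martingale differences, $\Rad_m\leq\sqrt{|J|m}$. So exact fictitious play has gap $O(\sqrt{|J|/\log n})$ for every information structure.
\end{remark}

\section{Monotone variational inequalities in Banach spaces}\label{monotone}

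Let $E$ be a real Banach space, $\C\subseteq E$ a nonempty bounded convex set and $F:\C\to E^*$. The variational inequality defined by $F$ asks for a zero of the gap function
$$
g(z):=\sup_{x\in\C}\la F(z),z-x\ra\geq0,\qquad z\in\C .
$$
Starting from $z_1\in\C$, the {\it generalized fictitious play} chooses $x_{n+1}\in\C$ and $z_{n+1}$ such that
\begin{equation}\label{gfp}
\la F(z_n),z_n-x_{n+1}\ra\geq g(z_n)-\epsilon_n,\qquad z_{n+1}=(1-\gamma_n)z_n+\gamma_nx_{n+1}.
\end{equation}
Hammond's procedure corresponds to $\gamma_n=1/(n+1)$ and $\epsilon_n=0$. We work under the following assumption.\medskip\\
{\bf(H2)} {\rm(i)} $F$ is $L$-Lipschitz and monotone, i.e.\ $\la F(z)-F(z'),z-z'\ra\geq0$ for all $z,z'\in\C$.\smallskip\\
{\rm(ii)} $\gamma_n\in(0,1)$, $\gamma_n\to0$ and $\sum_n\gamma_n=\infty$.\smallskip\\
{\rm(iii)} $0\in\C$, $\mathrm{diam}(\C)\leq1$ and $L+\sup_\C\|F\|\leq1$.\medskip

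Condition (iii) is only a normalization. It is obtained by translating and dilating $\C$ and by rescaling $F$, which multiplies $g$ and $\epsilon_n$ by a constant. We denote by $A_\C$ the game $(f,x)\mapsto\la f,x\ra$, where $f$ lies in the unit ball of $E^*$ and $x\in\C$. Finally, set $t_0:=0$, $t_1:=1$, $t_{k+1}:=t_k/(1-\gamma_k)$ for $k\geq1$, and
$$
\delta_n':=\frac1{t_n}\max\Big\{1,\;\max_{1\leq k<n}t_{k+1}(\epsilon_k+\gamma_k)\Big\}.
$$
Since $t_n$ increases to infinity, $\delta_n'\to0$. For Hammond's procedure, $t_n=n$ and $\delta_n'=1/n$.

\subsection{Convergence analysis}

Fix $n$, and write $\tau_k:=t_k/t_n$ and $x_1:=z_1$. Let $x(t):=x_{k+1}$ on $(\tau_k,\tau_{k+1}]$ for $0\leq k<n$. For $0\leq s<t\leq1$, denote by $\bar x_{s,t}$ the average of $x$ on $[s,t]$, and define
$$
z(t):=\bar x_{0,t},\qquad z(0):=z_1,\qquad\Phi(t):=tF(z(t)),\qquad G(t):=t\,g(z(t)).
$$
By \eqref{gfp} we have $z(\tau_k)=z_k$ for $1\leq k\leq n$. In particular, $G(1)=g(z_n)$.

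The next lemma replaces \eqref{basic}. Monotonicity is used in it over an arbitrary time interval. The corresponding one step inequality is in the proof of \cite[Theorem 3.1]{HS}, where the remaining term is controlled through the uniqueness and the continuity of the best response.

\begin{lemma}\label{vi_lemma}
The map $\Phi$ is $1$-Lipschitz, $G$ is $2$-Lipschitz, and
\begin{equation}\label{vi_basic}
G(t)-G(s)\leq\la\Phi(t)-\Phi(s),\bar x_{s,t}-x(t)\ra+\delta_n'\qquad\forall\;0\leq s<t\leq1 .
\end{equation}
\end{lemma}
\begin{proof}
Write $F_t:=F(z(t))$. We have
\begin{equation}\label{increments}
z(t)-z(s)=\frac{t-s}{t}\,(\bar x_{s,t}-z(s)),\qquad\Phi(t)-\Phi(s)=(t-s)F_t+s(F_t-F_s).
\end{equation}
By {\bf(H2)}(iii), it follows that $\Phi$ is $1$-Lipschitz. As $\|\Phi(s)\|\leq s$, each function $t\mapsto\la\Phi(t),z(t)-x'\ra$, with $x'\in\C$, is $2$-Lipschitz, and so is their supremum $G$.

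If $t\in(\tau_k,\tau_{k+1}]$ with $k\geq1$, then $\|z(t)-z_k\|\leq\gamma_k$, and \eqref{gfp} gives
$$
G(t)-t\la F_t,z(t)-x(t)\ra=t\sup_{x'\in\C}\la F_t,x_{k+1}-x'\ra\leq\tau_{k+1}(\epsilon_k+\gamma_k)\leq\delta_n' .
$$
For $k=0$ the same quantity is at most $\tau_1\leq\delta_n'$. We also have $G(s)\geq s\la F_s,z(s)-x(t)\ra$ and $tz(t)=sz(s)+(t-s)\bar x_{s,t}$. Hence
$$
G(t)-G(s)\leq s\la F_t-F_s,z(s)-x(t)\ra+(t-s)\la F_t,\bar x_{s,t}-x(t)\ra+\delta_n' .
$$
By monotonicity and the first identity in \eqref{increments}, $\la F_t-F_s,\bar x_{s,t}-z(s)\ra\geq0$. We may thus replace $z(s)$ by $\bar x_{s,t}$ on the right hand side, and the second identity in \eqref{increments} yields \eqref{vi_basic}.
\end{proof}

\begin{theorem}\label{vi}
Assume {\bf(H1)} and {\bf(H2)}, and let $m,n\in\N$ satisfy $2^m\delta_n'\leq1$. Then
$$
g(z_n)\leq\frac{\Rad_m(A_\C)+8}{m}.
$$
In particular, $g(z_n)\to0$ if $\Rad_m(A_\C)=o(m)$.
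\end{theorem}
\begin{proof}
Let $V$ be the span of $x_1,\dots,x_n$. The restriction of $\Phi(t)$ to $V$ is a $1$-Lipschitz curve in the finite dimensional space $V^*$. So it equals $\int_0^t\psi(r)\dd r$, with $\psi$ Borel and $\|\psi(r)\|\leq1$. By the Hahn--Banach theorem we regard each $\psi(r)$ as an element of the unit ball of $E^*$. Only its values on $V$ will be integrated. Extend $\psi$ and $x$ with period $1$, and set
$$
c(u):=\int_0^1\la\psi(r),x(r+u)\ra\dd r,\qquad Q(h):=\frac1{h^2}\int_0^h\int_0^hc(u-u')\dd u\dd u' .
$$
The function $c$ is continuous, and $|c|\leq1$, $|Q|\leq1$. Let $\omega$ be given by \eqref{omega} with $\kappa(t,r)=\la\psi(t),x(r)\ra$. Then
\begin{equation}\label{even_odd}
(h^2Q(h))'=\int_0^h[c(u)+c(-u)]\dd u,\qquad h\,\omega(h)=\int_0^h[c(-u)-c(u)]\dd u .
\end{equation}

Let $h\in(0,1]$. We take $s=t-h$ in \eqref{vi_basic} and integrate over $t\in[h,1]$. The left hand side gives $\int_{1-h}^1G-\int_0^hG\geq hG(1)-2h^2$. The bracket on the right hand side equals
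$$
\frac1h\int_0^h\int_0^h\la\psi(t-u),x(t-u')-x(t)\ra\dd u\dd u' .
$$
This expression is defined for every $t$, and its absolute value is at most $h$. Including $t\in[0,h]$ in the integration therefore costs at most $h^2$. By \eqref{even_odd}, its integral over $[0,1]$ is
$$
hQ(h)-\int_0^hc(u)\dd u=-\frac{h^2}2Q'(h)+\frac h2\,\omega(h).
$$
Dividing by $h^2$, we arrive at
$$
\frac{G(1)}h\leq-\frac12Q'(h)+\frac{\omega(h)}{2h}+3+\frac{\delta_n'}{h^2}.
$$
We integrate over $h\in[2^{-m},1]$. By Lemma \ref{tree},
$$
\int_{2^{-m}}^1\frac{\omega(h)}{2h}\dd h=\frac12\int_1^2\sum_{k=1}^m\omega(v2^{-k})\,\frac{\mathrm dv}{v}\leq\Rad_m(A_\C)\log2 .
$$
The other three terms contribute at most $1$, $3$ and $1$. Thus $mG(1)\leq\Rad_m(A_\C)+5/\log2$, and $5/\log2<8$.
\end{proof}

\subsection{A characterization of superreflexive spaces}

By Enflo's theorem \cite{Enflo}, a Banach space is {\it superreflexive} if and only if it has an equivalent uniformly convex norm. This property is preserved by isomorphisms, duals and finite products. We will use two classical results, both of which are presented in \cite{PisierBook}.
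\begin{itemize}
\item[{\rm(a)}] (Pisier \cite{Pisier}) If $E$ is superreflexive, there exist $p\in(1,2]$ and $C>0$ such that every finite sequence $(d_k)$ of $E$-valued martingale differences satisfies $\E\|\sum_kd_k\|^p\leq C^p\sum_k\E\|d_k\|^p$.
\item[{\rm(b)}] (James \cite{James}) If $E$ is not superreflexive, then for every $N$ there exist $v_1,\dots,v_N$ in the unit ball of $E$ and $w_1,\dots,w_N$ in the unit ball of $E^*$ such that $\la w_i,v_j\ra=\frac12\one_{\{i\leq j\}}$.
\end{itemize}

Statement (b) provides only finite ladders. The decay of $B$ away from the diagonal allows us to assemble them into a single game.

\begin{lemma}\label{embedding}
If $E$ is not superreflexive, there exist bounded sequences $(f_i)$ in $E^*$ and $(e_j)$ in $E$ such that $\la f_i,e_j\ra=B(i,j)$ for all $i,j\in\N$.
\end{lemma}
\begin{proof}
Call {\it block} a finite ordered family $(w_i,v_i)$ with $\|w_i\|\leq6$, $\|v_i\|\leq1$ and $\la w_i,v_j\ra=\one_{\{i\leq j\}}$. We first construct a sequence of blocks, of any prescribed sizes, such that the functionals of each block vanish on the vectors of all the others.

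Suppose that finitely many blocks have been chosen, and let $W$ be the span of their vectors. Choose a finite subset $\Xi$ of the unit ball of $E^*$ such that $\max_{\xi\in\Xi}\la\xi,u\ra\geq\|u\|/2$ for all $u\in W$. Let $E_0$ be the common kernel of $\Xi$ and of the functionals already chosen. For $u\in W$ and $e\in E_0$ we have $\|u\|\leq2\|u+e\|$, and hence $\|e\|\leq3\|u+e\|$. The space $E_0$ is closed and has finite codimension, so it is not superreflexive. We apply (b) in $E_0$ and multiply the functionals by $2$. Extended by $0$ on $W$, they have norm at most $6$ on $W\oplus E_0$. Their Hahn--Banach extensions give the next block.

For $k\geq0$ let $J_k:=\{2^k,\dots,2^{k+1}-1\}$, and define $k(i)$ by $i\in J_{k(i)}$. We use two blocks indexed by each $J_k$, the first one in reverse order. We obtain $(w_i,v_i)_{i\in\N}$ and $(\tilde w_i,\tilde v_i)_{i\in\N}$ such that
$$
\la w_i,v_j\ra=\one_{\{j\leq i\}},\qquad\la\tilde w_i,\tilde v_j\ra=\one_{\{i\leq j\}}\qquad\mbox{if } k(i)=k(j),
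$$
while all the other pairings vanish. For $2^k<i$, let $r(k,i)$ be the largest element of $J_k$ which is less than $i$. Define
$$
f_i:=\sum_{k:\,2^k<i}\frac{2^k}{i}\,w_{r(k,i)}-\frac{i}{2^{k(i)}}\,\tilde w_i,\qquad
e_j:=\frac{j}{2^{k(j)}}\,v_j+\sum_{k:\,2^k<j}\frac{2^k}{j}\,\tilde v_{r(k,j)} .
$$
Since $\sum_{2^k<i}2^k<2i$, we have $\|f_i\|\leq24$ and $\|e_j\|\leq4$. The pairing $\la w_{r(k,i)},v_j\ra$ equals $1$ if $k=k(j)$ and $j<i$, and $0$ otherwise. Likewise, $\la\tilde w_i,\tilde v_{r(k,j)}\ra$ equals $1$ if $k=k(i)$ and $i<j$, and $0$ otherwise. Comparing with \eqref{def_B}, we get $\la f_i,e_j\ra=B(i,j)$.
\end{proof}

We can now prove the characterization. Definition \ref{def_fp} applies without change to any bounded payoff.

\begin{theorem}\label{banach}
For a real Banach space $E$, the following assertions are equivalent.\smallskip\\
{\rm(i)} $E$ is superreflexive.\smallskip\\
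{\rm(ii)} For every Lipschitz monotone operator on a bounded convex subset of $E^*\times E$, every sequence \eqref{gfp} satisfying {\bf(H1)} and {\bf(H2)}{\rm(ii)} has $g(z_n)\to0$.\smallskip\\
{\rm(iii)} For all bounded closed convex sets $X\subseteq E^*$ and $Y\subseteq E$, every exact fictitious play for the payoff $\la x,y\ra$ has $\gap(p_n,q_n)\to0$.\smallskip\\
If they hold, there exists $\vartheta>0$, depending only on $E$, such that Hammond's procedure satisfies $g(z_n)=O((\log n)^{-\vartheta})$ for every Lipschitz monotone operator on a bounded convex subset of $E$ or of $E^*\times E$. If they fail, some play as in {\rm(iii)} has unique best responses and $\gap(p_n,q_n)=1$ for all $n$.
\end{theorem}
\begin{proof}
Assume (i) and let $Z$ be $E$ or $E^*\times E$. Then $Z^*$ is superreflexive. If $\C$ lies in the unit ball of $Z$, statement (a) applied in $Z^*$ gives
$$
\Rad_m(A_\C)\leq\sup_{\xi_1,\dots,\xi_m}\E\Big\|\sum_{k=1}^m\sigma_k\,\xi_k(\sigma_1,\dots,\sigma_{k-1})\Big\|\leq Cm^{1/p}.
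$$
Theorem \ref{vi} yields (ii), as well as the rate with $\vartheta=1-1/p$.

Assume (ii). On $\C=X\times Y$ consider the operator
$$
\la F(x,y),(x',y')\ra:=\la x,y'\ra-\la x',y\ra .
$$
It is bounded, linear and skew-symmetric, hence Lipschitz and monotone. The averages $z_n=\frac1n\sum_{k\leq n}(x_k,y_k)$ of an exact fictitious play follow Hammond's procedure for $F$, and $g(z_n)=\gap(p_n,q_n)$. This proves (iii).

Finally, suppose that (i) fails. Let $X$ and $Y$ be the closed convex hulls of the sequences $(f_i)$ and $(e_j)$ in Lemma \ref{embedding}. By Lemma \ref{example} and the bound $\|f_i\|\leq24$, the inequality
$$
\la x,e_1+\dots+e_n\ra+\frac{\|x-f_{n+1}\|}{288}\leq\frac n2
$$
holds for $x=f_i$, $i\in\N$, with equality for $i=n+1$. By convexity and continuity it holds for all $x\in X$. Thus $f_{n+1}$ is the unique best response to the average of $e_1,\dots,e_n$. In the same way, $e_{n+1}$ is the unique best response to the average of $f_1,\dots,f_n$. Therefore $(f_n,e_n)$ is an exact fictitious play whose gap equals $1$ at every round, and (iii) fails.
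\end{proof}

\begin{remark}
{\rm(i)} Reflexivity is not sufficient. In the $\ell^2$-sum of the spaces $\ell^1_N$, $N\in\N$, which is reflexive but not superreflexive, the sets $X$ and $Y$ above are weakly compact and the game has a saddle point.\smallskip\\
{\rm(ii)} Norm compactness is sufficient in every Banach space. Indeed, if $\C$ satisfies {\bf(H2)}{\rm(iii)} and contains an $\eta$-net with $N_\eta$ points, then $\Rad_m(A_\C)\leq\eta m+\sqrt{2m\log N_\eta}$ by Remark \ref{known}{\rm(i)}.\smallskip\\
{\rm(iii)} In a Hilbert space one can take $p=2$, which gives $g(z_n)=O((\log n)^{-1/2})$ independently of the dimension. Proposition \ref{sharp} concerns the dependence on $\Rad_m$, and we do not claim that $\vartheta=1-1/p$ is the best exponent for a given space.
\end{remark}

\end{document}
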